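\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\int_\T}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hth}{\widehat\theta}
\newcommand{\Tm}{T_{\max}}
\allowdisplaybreaks

\begin{document}
\title{Global bounded entropy solutions to the one-dimensional
Euler--Fourier system with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
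\maketitle

\begin{abstract}
\noindent
On the one-dimensional torus, we study the equations of an inviscid heat-conducting ideal gas,
\[
\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\[1mm]
(\rho u)_t+(\rho u^2+\rho\theta)_x=0,\\[1mm]
\big(\frac12\rho u^2+c\rho\theta\big)_t+\big(\frac12\rho u^3+(c+1)\rho u\theta\big)_x=\kappa\theta_{xx},
\end{array}\right.
\]
with arbitrary constants $c>0$ and $\kappa>0$. For all smooth initial data with positive density
and temperature, whatever their size, we construct global weak solutions which satisfy the
Clausius--Duhem inequality and for which
\[
\rho,\quad \frac1\rho,\quad u,\quad \theta,\quad \frac1\theta\quad\mbox{and}\quad\theta_x
\]
are bounded. They agree with the classical solution up to any prescribed time within its life span,
and they reach equilibrium in finite time. The construction uses convex integration, and the
solutions are not unique.
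\end{abstract}

\section{Introduction}
We consider the Euler--Fourier system
\begin{equation}\label{0}
\left\{\begin{array}{ll}
\rho_t+(\rho u)_x=0, & x\in\T,\ t>0,\\[1mm]
(\rho u)_t+(\rho u^2+\rho\theta)_x=0, & x\in\T,\ t>0,\\[1mm]
\big(\frac12\rho u^2+c\rho\theta\big)_t+\big(\frac12\rho u^3+(c+1)\rho u\theta\big)_x=\kappa\theta_{xx},
\qquad & x\in\T,\ t>0,\\[1mm]
(\rho,u,\theta)(x,0)=(\rho_0,u_0,\theta_0)(x), & x\in\T,
\end{array}\right.
\end{equation}
on $\T=\R/\Z$. It governs the density $\rho$, the velocity $u$ and the temperature $\theta$ of an
ideal gas with adiabatic exponent $\gamma=1+\frac1c$, heat conductivity $\kappa>0$ and no viscosity.
The second law of thermodynamics takes the form of the Clausius--Duhem inequality (\cite{dafermos})
\begin{equation}\label{CD}
S_t+(Su)_x\ge\kappa\Big(\frac{\theta_x}{\theta}\Big)_x,\qquad S=\rho\,(c\ln\theta-\ln\rho).
\end{equation}
To develop a global theory for large data for the one-dimensional Euler--Fourier system is the first
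of the five open problems in Serre's list \cite{serre}.

\medskip\noindent
{\bf Smooth solutions and their breakdown.}\quad
Near a constant state, heat conduction alone keeps smooth solutions smooth for all times
(\cite{slemrod}, \cite{kawashima}), and the stability of Riemann wave patterns is studied in
\cite{GLWX}. For large data the situation is different. As shown in \cite{DH} for a class of
thermoelastic materials, conduction does not prevent steep waves from breaking. Global large
solutions are known for a model of thermoelasticity whose hyperbolic part is linear (\cite{BC}).
In (\ref{0}), however, the hyperbolic part is quasilinear, with a sound speed $\sqrt\theta$ that
depends on the parabolic unknown. We are not aware of any earlier result which provides global weak
solutions of (\ref{0}) for all smooth data and all $\gamma>1$.

\medskip\noindent
{\bf Weak solutions by convex integration.}\quad
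In three dimensions, Chiodaroli, Feireisl and Kreml \cite{CFK} adapted the method of De Lellis and
Sz\'ekelyhidi \cite{DS} to obtain infinitely many weak solutions of the Euler--Fourier system for all
smooth data. They use the equation for the internal energy, and they obtain conservation of total
energy for suitably chosen initial velocities. Their oscillations are solenoidal and have no
analogue in one dimension.

The study of one-dimensional entropy solutions as differential inclusions was proposed by Kirchheim,
M\"uller and \v Sver\'ak \cite{KMS}. For the $p$-system with one entropy, the simplest configurations
that would allow convex integration were ruled out in \cite{LP} and \cite{JT}. Recently, Krupa
\cite{krupa} carried out convex integration for a one-dimensional system with a strictly convex
entropy, and in \cite{psystem} it was shown that the inclusion for the $p$-system has a nontrivial
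rank-one convex hull and admits convex integration solutions.

\medskip\noindent
{\bf Main results: Global existence for smooth data of any size.}\quad
We show that one-dimensional convex integration can be used to continue every smooth solution of
(\ref{0}) for all times, with all three conservation laws holding locally.

\begin{theo}\label{main}
Let $c>0$ and $\kappa>0$, and let $\rho_0,u_0,\theta_0\in C^\infty(\T)$ with $\rho_0>0$ and
$\theta_0>0$. Let $\Tm\in(0,\infty]$ be the life span of the smooth solution of (\ref{0}), and let
$T\in(0,\Tm)$. Then (\ref{0}) has a global entropy solution in the sense of Definition \ref{dw}
which coincides with the smooth solution for $t\le T$. Its temperature is continuous, and there is
$C>0$ such that
\begin{equation}\label{bounds}
\frac1C\le\rho\le C,\qquad \frac1C\le\theta\le C\qquad\mbox{and}\qquad |u|+|\theta_x|\le C
\qquad\mbox{a.e.~in }\T\times(0,\infty).
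\end{equation}
For all large $t$ it equals the constant state with the same mass, momentum and energy as the data.
Unless the smooth solution is constant at time $T$, there are infinitely many such solutions.
\end{theo}

This answers the existence question in \cite{serre} for smooth periodic data, with (\ref{CD}) as the
admissibility condition. It does not settle that problem in full. We do not treat data which merely
have finite energy and entropy, and we do not claim that our solutions are vanishing viscosity
limits. Nor do we obtain the stronger form of (\ref{CD}), used in weak--strong uniqueness theorems,
in which $\kappa\theta_x^2/\theta^2$ is added on the right. The two forms impose the same condition
on shocks, but our construction uses the room between them.

\medskip\noindent
{\bf Challenges and ideas.}\quad
Fine sound waves superposed on a mean flow raise its pressure from $\rho\theta$ to some
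$P>\rho\theta$, and they carry the kinetic energy $\frac12(P-\rho\theta)$ per unit length. In Section
\ref{geo} we show that such oscillations can produce {\em any} positive excess pressure together
with {\em any} energy flux, at an arbitrarily small cost in entropy. This requires oscillations of
arbitrarily high Mach number, which we reach through a sequence of jumps that each give a definite
gain. Section \ref{ci} turns such mean flows into exact solutions with continuous temperature.

What remains is a control problem. Given a small reserve of energy, we have to keep a large flow
smooth by applying an excess pressure which is positive and small in $L^1$. In Section \ref{steer}
we place it where the compression is fastest. If $\eps$ is its integral, then energy is recovered at
the rate $\eps M(t)$, where $M(t)=\max_x(-u_x)$, so that
\begin{equation}\label{M}
\int^\infty M(t)\,dt<\infty .
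\end{equation}
For a prescribed temperature, (\ref{M}) propagates $H^1$ regularity. The true temperature may vary
too quickly in time for this argument. We therefore replace it by frozen upper bounds taken from a
fixed dense list, and use (\ref{M}) a second time to show that only finitely many replacements occur
in finite time. In Section \ref{end} the initial reserve is extracted from a temperature gradient.

\section{Solution concept and known local theory}
We use the following notion of solution.

\begin{defi}\label{dw}
A triple $(\rho,u,\theta)$ with $\rho>0$ and $\theta>0$, such that $\rho,\frac1\rho,u,\theta,\frac1\theta$
and $\theta_x$ belong to $L^\infty_{loc}(\T\times[0,\infty))$, is a {\em global entropy solution} of
(\ref{0}) if it satisfies the three equations in (\ref{0}) and the inequality (\ref{CD}) in
$\cD'(\T\times(0,\infty))$, and if $(\rho,u,\theta)(\cdot,t)\to(\rho_0,u_0,\theta_0)$ in $L^1(\T)$ as
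$t\searrow0$.
\end{defi}

After dividing $\rho$ and $\kappa$ by the total mass and making a Galilean transformation, we may
assume that $\io\rho_0=1$ and $\io\rho_0u_0=0$. We write
\[
E_0:=\io\Big(\frac12\rho_0u_0^2+c\rho_0\theta_0\Big)\qquad\mbox{and}\qquad\theta_\infty:=\frac{E_0}{c}.
\]
Smooth flows will mostly be described in the mass coordinate $y\in\T$. It is related to $x$ by
$x=X(y,t)$, where $X_y=v:=\frac1\rho$ and $X_t=u$. In this coordinate (\ref{0}) becomes the case
$r=\varphi=0$ of
\begin{equation}\label{forced}
\left\{\begin{array}{l}
v_t=u_y,\\[1mm]
u_t+\big(\frac\theta v\big)_y=-r_y,\\[1mm]
c\theta_t+\frac\theta v u_y=\kappa\big(\frac{\theta_y}v\big)_y-\frac32ru_y-\frac12r_tv-\varphi_y.
\end{array}\right.
\end{equation}
For given functions $r$ and $\varphi$, this is a symmetrizable hyperbolic system for $(v,u)$ coupled
to a parabolic equation for $\theta$. The standard local theory for such systems (\cite{VH},
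\cite{kawashima}), applied in $H^4(\T)$, gives the following.

\begin{lem}\label{local}
Let smooth data with $v>0$ and $\theta>0$ be prescribed at time $t_0$. Then there are $\tau\in(0,1)$
and $C>0$ such that for all $r,\varphi\in C^\infty(\T\times[t_0,t_0+1])$ with $C^6$ norms at most $1$,
(\ref{forced}) has a unique smooth solution on $\T\times[t_0,t_0+\tau]$ with these data. It satisfies
$v\ge\frac1C$, $\theta\ge\frac1C$ and $\|(v,u,\theta,\theta_y)\|_{C^1}\le C$.
\end{lem}

\section{A large set of relaxed states}\label{geo}
A {\em state} is a vector $W=(\rho,m_1,m_2,m_3,\eta,\zeta,q)\in\R^7$ with $\rho>0$, and closures are
taken within this half-space. To a state and a temperature $\theta>0$ we assign
\begin{equation}\label{fields}
\begin{gathered}
J=\theta^{1/2}m_1,\qquad \Pi=\theta(m_2+\rho),\qquad E=\tfrac12\Pi+(c-\tfrac12)\rho\theta,\qquad
Q=\theta^{3/2}q,\\
F=\theta^{3/2}\big(\tfrac12m_3+(c+1)m_1-q\big),\qquad S=c\rho\ln\theta-\eta,\qquad
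G=\theta^{1/2}(cm_1\ln\theta-\zeta-q).
\end{gathered}
\end{equation}
A pair $(W,\theta)$ of bounded functions on $\T\times(0,\infty)$, with $\theta$ continuous and bounded
away from zero, is a {\em relaxed solution} if, in the sense of distributions,
\begin{equation}\label{relax}
\rho_t+J_x=0,\qquad J_t+\Pi_x=0,\qquad E_t+F_x=0,\qquad S_t+G_x\ge0,\qquad \kappa\theta_x=Q.
\end{equation}
If $W$ takes its values in
\[
K:=\big\{(\rho,\rho\xi,\rho\xi^2,\rho\xi^3,\rho\ln\rho,\rho\xi\ln\rho,q)\ :\ \rho>0,\ \xi\in\R,\ q\in\R\big\},
\]
then (\ref{relax}) is exactly (\ref{0}) and (\ref{CD}), with $u=\theta^{1/2}\xi$. For a general state
we put $\xi:=m_1/\rho$ and define its {\em type} $(a,b,f,g)$ by
\[
a=\frac{m_2}\rho-\xi^2,\qquad b=\frac\eta\rho-\ln\rho,\qquad f=\frac{\zeta-\xi\eta}\rho,\qquad
g=\frac{m_3}\rho-\xi^3-3\xi a .
\]
Thus $K$ consists of the states of type zero.

The {\em wave directions} are the vectors
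\begin{equation}\label{D}
D=\big(\alpha,\ \alpha\sigma,\ \alpha(\sigma^2-1),\ \alpha(\sigma^3-3\sigma)+2\omega,\ \beta,\
\sigma\beta-\omega,\ \omega\big),\qquad \alpha,\sigma,\beta,\omega\in\R,
\end{equation}
together with all vectors whose only nonzero entries are those for $m_3$ and $\zeta$. The former
will correspond to waves of speed $\theta^{1/2}\sigma$, and the latter to waves which depend on time
only. A {\em wave segment} is a possibly degenerate segment parallel to a wave direction. For a set
$\cN$ of states we let $\cN^{(0)}:=\cN$, and we let $\cN^{(k+1)}$ be the union of all wave segments with
endpoints in $\cN^{(k)}$. The {\em hull} of $\cN$ is $\bigcup_k\cN^{(k)}$. Translating segments shows
that all these sets are open if $\cN$ is open.

The following affine maps preserve wave directions and types: translation of $q$; the scaling
\[
W\mapsto\lambda\,(\rho,m_1,m_2,m_3,\eta+\rho\ln\lambda,\zeta+m_1\ln\lambda,q),\qquad\lambda>0;
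\]
and the boost which replaces $m_j$ by $\sum_i\binom ji k^{j-i}m_i$, with $m_0:=\rho$, and $\zeta$ by
$\zeta+k\eta$. The boost changes $\sigma$ into $\sigma+k$. By these maps each state can be
{\em normalized} to $(1,0,a,g,b,f,0)$. Wave directions are also preserved by the {\em reflection},
which reverses the signs of $m_1,m_3,\zeta,q$, and hence those of $f$ and $g$.

If $W$ is normalized and $D$ is as in (\ref{D}) with $\alpha=1$, then $W+sD$ has $\rho=1+s$ and
$\xi=\sigma s/\rho$, and its type is given by
\begin{equation}\label{line}
\begin{aligned}
\rho\,a(s)&=a-s+\sigma^2s/\rho, &\quad
\rho\,f(s)&=f+(\sigma\beta-\omega)s-\xi(b+\beta s),\\
\rho\,b(s)&=b+\beta s-\rho\ln\rho, &
\rho\,g(s)&=g+(\sigma^3-3\sigma+2\omega)s-\rho\xi^3-3\xi\rho\,a(s).
\end{aligned}
\end{equation}

We begin close to $K$. Let
\[
e_\pm:=\tfrac12(a\pm f),\qquad d_\pm:=\tfrac12\big(a-2b\pm\tfrac g3\big),\qquad
N(W):=|\ln\rho|+|\xi|+\ln\Big(1+\frac{|q|}\rho\Big),
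\]
and for $r>0$ let $\cU_r$ be the open set of states with $|e_\pm-r^2|<\frac14r^2$ and $|d_\pm|<r^3$.
The next lemma provides an in-approximation in the sense of \cite{MS}. It is a counterpart of the
nontriviality result in \cite{psystem}, and we give a direct proof in the form needed here.

\begin{lem}\label{split}
There are $r_0>0$ and $C_0>0$ such that for $r\in(0,r_0)$, each $W\in\cU_r$ satisfies
$0<b\le\ln(1+a)$ and lies in the hull of four states $W_i\in\cU_{r/2}$ with $N(W_i)\le N(W)+C_0r$.
\end{lem}
\begin{proof}
The first claim holds because $b=\frac a2+O(r^3)$ and $\frac32r^2<a<\frac52r^2$.

Now let $W$ be normalized with $\frac12r^2\le e_+\le2r^2$, $|e_-|\le2r^2$ and $|d_\pm|\le2r^3$. Put
\[
k:=e_+-\frac{r^2}4,\qquad \mu:=\frac{3d_+}k=O(r),\qquad \nu:=\frac{2k-\mu^2}6=O(r^2).
\]
Choose $\sigma=\sqrt{1+\mu}$, $\beta=1+\frac\mu2+\nu$, and $\omega$ such that
$\sigma^3-3\sigma+2\omega=3a-6\nu$. Then $\sigma\beta-\omega=\mu+O(r^2)$. For $s=O(r)$, (\ref{line})
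shows that $a$ and $f$ both change by $\mu s-s^2+O(r^3)$, while $a-2b$ and $\frac g3$ both change by
$-2\nu s-\mu s^2+\frac23s^3+O(r^4)$. Hence
\begin{align*}
e_+(s)&=e_++\mu s-s^2+O(r^3), & e_-(s)&=e_-+O(r^3),\\
d_+(s)&=d_+-2\nu s-\mu s^2+\tfrac23s^3+O(r^4), & d_-(s)&=d_-+O(r^4).
\end{align*}
The two roots of $s^2=\mu s+k$ have opposite signs, are $O(r)$, and satisfy
$s^3=(\mu^2+k)s+\mu k$. By our choice of $\mu$ and $\nu$, at both of them
$e_+(s)=\frac14r^2+O(r^3)$ and $d_+(s)=O(r^4)$.

Given $W\in\cU_r$, we apply this splitting, and then its reflected version to both endpoints. For
small $r$ the four resulting states lie in $\cU_{r/2}$. When the normalization is undone, each step
changes $\ln\rho$ and $\xi$ by $O(r)$, and $q$ by $O(\rho r)$. This gives the bound for $N$.
\end{proof}

For $R>0$ let $\cH^R$ be the hull of $\bigcup_{r<r_0}\{W\in\cU_r: N(W)+2C_0r<R\}$. This set is open,
bounded and invariant under reflection, and $\rho\ge e^{-R}$ on it. Iterating Lemma \ref{split}
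shows that
\begin{equation}\label{reduce}
\cH^R\mbox{ is the hull of }\{W\in\cH^R:\operatorname{dist}(W,K)<\delta\}\qquad\mbox{for each }\delta>0.
\end{equation}
The increasing union $\cH:=\bigcup_R\cH^R$ is the hull of $\bigcup_{r<r_0}\cU_r$. Whether a state
belongs to $\cH$, or to $\overline\cH$, therefore depends only on its type, and we use the same
symbols for the corresponding sets of types.

\begin{lem}\label{basic}
(i) If $(a,b,f,g)\in\cH$, then $0<b\le\ln(1+a)$ and $(a,b,0,0)\in\cH$.\\
(ii) A wave segment with one endpoint in $\cH$ and the other in $\overline\cH$ lies in $\overline\cH$.
\end{lem}
\begin{proof}
The set $\{b>0\}=\{\eta>\rho\ln\rho\}$ is convex. The inequality $b\le\ln(1+a)$ means that
$\rho e^{\eta/\rho}\le\rho(m_2+\rho)-m_1^2$. Here the left side is convex, and the right side is affine
on wave segments. So both inequalities pass from the sets $\cU_r$ to their hull. The normalized
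states of types $(a,b,f,g)$ and $(a,b,-f,-g)$ span a wave segment, and its midpoint gives the rest of
(i). For (ii), translate the segment slightly so that both endpoints lie in the open set $\cH$.
\end{proof}

To leave the neighborhood of $K$ we use jumps of large amplitude. Let $W$ be normalized of type
$(a_0,b_0,f_0,g_0)$, let $a>a_0\ge0$ and $b\ge0$, and for $s>0$ and $\rho=1+s$ choose $\alpha=1$ and
\begin{equation}\label{par}
\sigma=\pm\sqrt{\frac{\rho(\rho a+s-a_0)}s},\qquad
\beta=\frac{\rho(b+\ln\rho)-b_0}s,\qquad
\omega=\frac{f_0+\sigma(b-b_0+\ln\rho)}s .
\end{equation}
Inserting this into (\ref{line}), we find that $W+sD$ has the type $(a,b,0,\sigma h(s)/\rho)$, where
\begin{equation}\label{h}
h(s)=(1-s)\Big(a+\frac{s-a_0}\rho\Big)-\frac{3s(1+a_0)}\rho+2(b-b_0+\ln\rho)+\frac{g_0+2f_0}\sigma .
\end{equation}
When $W\in K$, the segment from $W$ to a zero of $h$ passes through values of $a$ larger than the one
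at its end. This has the following consequence.

\begin{lem}\label{unb}
$\cH$ contains types $(a,b,0,0)$ with arbitrarily large $a$.
\end{lem}
\begin{proof}
Let $W\in K$ be normalized, and let $a>0$ and $b\ge0$. Then
\[
h(s)=(1-s)a+2b-\Big(\rho-\frac1\rho-2\ln\rho\Big)
\]
decreases strictly from $a+2b$ to $-\infty$. Its unique zero $s$ depends continuously on $(a,b)$.
Put $x:=s/\rho$. By (\ref{line}), the first entry of the type of $W+s'D$, $0\le s'\le s$, is
\[
A(x')=(\sigma^2-1)x'-\sigma^2x'^2,\qquad x'=\frac{s'}{1+s'}\in[0,x].
\]
The equation $h(s)=0$ can be written as $\sigma^2x(1-2x)=3x-2(b+\ln\rho)$. Since $\ln\rho>x$, it gives
\[
A'(x)=2-\frac{2(b+\ln\rho)}x<0 .
\]
Hence $\Gamma(a,b):=\max_{[0,x]}A-a$ is positive and continuous on $(0,\infty)\times[0,\infty)$.

Let $a^\star$ be the supremum of $a$ over all types $(a,b,0,0)\in\cH$. Since $K\subset\overline\cH$,
Lemma \ref{basic} shows that $a+\Gamma(a,b)\le a^\star$ for each such type. If $a^\star$ were finite,
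this would contradict the fact that $\Gamma$ has a positive minimum on
$[\frac12a^\star,a^\star]\times[0,\ln(1+a^\star)]$.
\end{proof}

Thin fast pulses made of these states carry stress and energy flux, but in the limit they carry
neither mass nor entropy.

\begin{lem}\label{free}
If $0<b<r_0^2$, $a\ge2b$ and $g\in\R$, then $(a,b,0,g)\in\cH$.
\end{lem}
\begin{proof}
Let $W\in\overline\cH$ be normalized. Take types $(a,b,0,0)\in\cH$ with $a\to\infty$, so that
$b=O(\ln a)$ by Lemma \ref{basic}. For large $a$ and either sign in (\ref{par}) we have
$h(\frac12)>0>h(2)$, and so $h$ has a zero in $(\frac12,2)$. For the corresponding direction $D$, Lemma
\ref{basic} gives $W+s'D\in\overline\cH$ for $0\le s'\le\frac12$. Moreover $|\sigma|\to\infty$,
$\beta=O(\ln|\sigma|)$ and $\omega=O(|\sigma|\ln|\sigma|)$.

Fix $\lambda>0$. Taking $s'=\lambda|\sigma|^{-3}$ and passing to the limit, we see that $m_3$ can be
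changed by $\pm\lambda$ without leaving $\overline\cH$. Thus membership in $\overline\cH$ does not
depend on $g$. Taking $s'=\lambda\sigma^{-2}$, resetting $m_3$ and passing to the limit, we then see
that $a$ can be increased by $\lambda$. Therefore $\overline\cH$ contains the open set $\mathcal V$ of
all states whose type arises from one in $\cH$ by increasing $a$ by a nonnegative amount and changing
$g$.

The wave directions span $\R^7$, so we can fix a basis $D_1,\dots,D_7$ of wave directions. Let
$W\in\mathcal V$ and let $\delta>0$ be small. Since $\cH$ is open and dense in $\mathcal V$, there are
points $Y$ arbitrarily close to $W$ such that all the points $Y\pm\delta D_1\pm\dots\pm\delta D_7$ lie
in $\cH$. The parallelepiped which they span lies in $\cH$ and contains $W$. Hence
$\mathcal V\subset\cH$, and the claim follows from $(2b,b,0,0)\in\cU_{\sqrt b}$.
\end{proof}

To obtain bounded solutions, we need a version which is uniform as the state approaches $K$.

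\begin{lem}\label{cone}
For each $\Lambda\ge3$ there is $R>0$ such that $\cH^R$ contains all states with
\begin{equation}\label{conec}
N(W)\le\Lambda,\qquad 0<b\le\tfrac12r_0^2,\qquad 3b\le a\le\Lambda b,\qquad f=0,\qquad |g|\le\Lambda b .
\end{equation}
\end{lem}
\begin{proof}
The maps which undo the normalization of states with $N\le\Lambda$ send each $\cH^R$ into a common
$\cH^{R'}$, so it suffices to treat normalized states. By Lemma \ref{free} and compactness, we may
also assume that $b$ is small.

Let $W_0\in K$ be normalized. For small $s_1>0$ define $D$ by $\alpha=1$, $\sigma=2\Lambda$ and
\[
\beta=\frac{(1+s_1)(s_1^2+\ln(1+s_1))}{s_1},\qquad \omega=\frac{\sigma(s_1^2+\ln(1+s_1))}{s_1}.
\]
By (\ref{line}), $W_0+s_1D$ has $b=s_1^2$, $f=0$ and $a=(\sigma^2-1)s_1+O(s_1^2)$, so it lies in $\cH$ by
Lemma \ref{free}. The derivative of the type at $W_0$ in the direction $D$ is
$(\sigma^2-1)(1,0,0,\sigma)+O(s_1)$.

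Let $W$ be normalized of type $(a,b,0,0)$ with $3b\le a\le\Lambda b$. For $0\le s\le b$, the type of
$W-sD$ is
\[
(a,b,0,0)-s(\sigma^2-1)(1,0,0,\sigma)+O(s_1b+b^2),
\]
with constants depending only on $\Lambda$. Fix $s_1$ small, and then let $b$ be small. By the
intermediate value theorem there is $s\in(0,b)$ at which this type has the form $(2b',b',f',-g')$.
Here $\frac12b<b'<2b$, $|f'|<\frac12b'$ and $g'=\sigma(a-2b)+O(s_1b+b^2)$, so that
$g^+:=(1-s)g'\ge\Lambda b$.

Let $W^+$ be normalized of type $(a,b,0,g^+)$. Then $W^+-sD$ has the type $(2b',b',f',0)$, so it lies in
$\cU_{\sqrt{b'}}$, and it is close to $W_0$. The state $W^++s_1D$ is within $O(b)$ of $W_0+s_1D$. Hence
$W^+\in\cH^R$ with $R$ independent of $a$ and $b$. The wave segment from $W^+$ to its reflection contains
all the required states.
\end{proof}

\section{From relaxed solutions to entropy solutions}\label{ci}
Throughout this section, $(\overline W,\overline\theta)$ is a relaxed solution, and
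$\cO\subset\T\times(0,\infty)$ is a nonempty bounded open set such that for some $R>0$,
\begin{equation}\label{sub}
(\overline W,\overline\theta)\mbox{ is smooth in }\cO,\qquad \overline W\in\cH^R\mbox{ in }\cO,\qquad
\overline W\in K\mbox{ a.e.~outside }\cO .
\end{equation}
Let $X_0$ be the set of relaxed solutions $(W,\theta)$ which satisfy (\ref{sub}) and
$\frac12\overline\theta<\theta<2\overline\theta$, and which agree with $(\overline W,\overline\theta)$
outside a compact subset of $\cO$. Let $X$ be its closure with respect to weak convergence of $W$ in
$L^2(\cO)$ and uniform convergence of $\theta$. Since $\cH^R$ is bounded, $X$ is a complete metric
space. Its elements are relaxed solutions, because (\ref{fields}) is linear in $W$.

The following perturbation makes $\theta_x$ oscillate while changing $\theta$ only slightly.

\begin{lem}\label{pert}
Let $\cN\subset\cH^R$ be open, $(W,\theta)\in X_0$ and $\delta>0$. Then there is $(W',\theta')\in X_0$,
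at distance less than $\delta$ from $(W,\theta)$, such that
$|\cO\cap\{W'\notin\cN\}|\le|\cO\cap\{W\notin\cN^{(1)}\}|+\delta$.
\end{lem}
\begin{proof}
Take a point of the open set $\cO\cap\{W\in\cN^{(1)}\}$, and let $W_\star$ and $\theta_\star$ be the values
there. There are a wave direction $D$, possibly zero, and $s_1<0<s_2$ with $W_\star+s_iD\in\cN$. Choose a
smooth periodic function $h$ such that $h'''$ has values in $[s_1,s_2]$ and equals $s_1$ or $s_2$ except
on a small fraction of its period. Let $B$ be a small ball around the point, and let
$\chi\in C_0^\infty(B;[0,1])$ be equal to $1$ except on a small fraction of $B$.

For fixed $\theta$, (\ref{fields}) defines a linear isomorphism
$L_\theta:W\mapsto(\rho,J,\Pi,F,S,G,Q)$. If $D$ is of the form (\ref{D}), then
\[
L_{\theta_\star}D=\Big(\alpha,\ \alpha\varsigma,\ \alpha\varsigma^2,\
\tfrac\alpha2\varsigma^3+(c-\tfrac12)\alpha\theta_\star\varsigma,\ \widehat\beta,\
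\widehat\beta\varsigma,\ \kappa\widehat\omega\Big),
\]
where $\varsigma=\theta_\star^{1/2}\sigma$, $\widehat\beta=c\alpha\ln\theta_\star-\beta$ and
$\widehat\omega=\theta_\star^{3/2}\omega/\kappa$. For large $\lambda$ let
\[
\psi:=\lambda^{-3}\chi\,h\big(\lambda(x-\varsigma t)\big),\qquad
\pi:=\alpha(\theta\psi_{xx}-\theta_x\psi_x)+\widehat\omega\big(\rho\psi_x+\tfrac\alpha2\psi_{xx}^2\big),
\]
and define
\begin{gather*}
\rho'=\rho+\alpha\psi_{xxx},\qquad J'=J-\alpha\psi_{xxt},\qquad \Pi'=\Pi+\alpha\psi_{xtt},\qquad
\rho'\theta'=\rho\theta+\pi_x,\\
F'=F-\tfrac\alpha2\psi_{ttt}-(c-\tfrac12)\pi_t,\qquad S'=S+\widehat\beta\psi_{xxx},\qquad
G'=G-\widehat\beta\psi_{xxt},\qquad Q'=\kappa\theta'_x .
\end{gather*}
Let $W'$ be the preimage of these fields under $L_{\theta'}$. Then (\ref{relax}) holds exactly, with the
same entropy production as before. Differentiating $\pi$ gives
\[
\theta'=\theta+\widehat\omega\psi_{xx}+\frac{(\widehat\omega\rho_x-\alpha\theta_{xx})\psi_x}{\rho'}
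\qquad\mbox{and}\qquad \pi_t=\alpha\theta\psi_{xxt}+O(\lambda^{-1}).
\]
For small $B$ and large $\lambda$, the function $\rho'$ is bounded away from zero. Therefore
$\theta'=\theta+O(\lambda^{-1})$ and $\theta'_x=\theta_x+\widehat\omega\chi h'''+O(\lambda^{-1})$, and so
\begin{equation}\label{Wp}
\limsup_{\lambda\to\infty}\ \sup_B|W'-W-\chi h'''D|\le C\sup_B|\theta-\theta_\star|,
\end{equation}
with $C$ independent of $B$, $\chi$ and $h$.

For a wave direction of the second kind, $L_{\theta_\star}D=(0,0,0,\frac\alpha2,0,\widehat\beta,0)$ with
some $\alpha$ and $\widehat\beta$. We then use the same formulas with
$\psi:=\lambda^{-3}\chi\,h(-\lambda t)$ and $\pi:=0$, except that
$(S',G'):=(S,G)+\widehat\beta(\psi_{xtt},-\psi_{ttt})$. Again (\ref{relax}) and (\ref{Wp}) hold.

The segment $W_\star+[s_1,s_2]D$ is a compact subset of $\cH^R$. For all small $B$ and then large
$\lambda$, we thus have $W'\in\cH^R$ in $B$, and $W'\in\cN$ except on a small fraction of $B$. Also
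$\chi h'''\rightharpoonup0$ as $\lambda\to\infty$. By Vitali's covering theorem, finitely many disjoint
balls of this kind, with the right side of (\ref{Wp}) as small as we wish, cover
$\cO\cap\{W\in\cN^{(1)}\}$ up to a set of small measure. Perturbing in each of them proves the claim.
\end{proof}

We can now apply the Baire category argument of \cite{kirchheim}, as in \cite{DS}.

\begin{lem}\label{baire}
There are infinitely many $(W,\theta)\in X$ with $W\in K\cap\overline{\cH^R}$ a.e.~in $\cO$.
\end{lem}
\begin{proof}
Let $(W,\theta)\in X_0$, $\delta>0$ and $\cN:=\cH^R\cap\{\operatorname{dist}(\cdot,K)<\delta\}$. By
(\ref{reduce}), $|\cO\cap\{W\notin\cN^{(k)}\}|<\delta$ for some $k$. Applying Lemma \ref{pert} $k$ times,
we see that each element of $X_0$, and hence of $X$, is a limit of $(W_j,\theta_j)\in X_0$ with
$\int_\cO\operatorname{dist}(W_j,K)\to0$.

The map $(W,\theta)\mapsto W$ from $X$ into $L^2(\cO)$ with its norm topology is a pointwise limit of
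continuous maps, namely of finite-dimensional projections. Its points of continuity are therefore
dense in $X$. At each of them the above approximation converges strongly, so that
$W\in K\cap\overline{\cH^R}$ a.e.~in $\cO$. If there were only finitely many such points, then
$(\overline W,\overline\theta)$ would be one of them. This is impossible, since $b>0$ on $\cH^R$.
\end{proof}

\section{Steering a large flow to rest}\label{steer}
We now work in the mass coordinate. A {\em motion} is a positive function $v(y,t)$ with $\io v=1$
which is smooth on the closed strips of a locally finite partition of its time interval, and for
which $v$ and $v_t$ are continuous. It determines a velocity $u$ and a stress $P$ through
\begin{equation}\label{mot}
v_t=u_y,\qquad \io u=0,\qquad u_t+P_y=0,
\end{equation}
where $P$ is unique up to a function of $t$. Given smooth positive initial values, it also determines
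a temperature through the equation
\begin{equation}\label{heat}
(c\ln\theta+\ln v)_t=\kappa\Big(\frac{(\ln\theta)_y}v\Big)_y,
\end{equation}
which is linear and parabolic for $\ln\theta$. We write
\[
w:=\frac{v_t}v,\qquad M:=\max_\T(-w)\ge0,\qquad \cD:=\kappa\io\frac{\theta_y^2}{v\theta},\qquad
\cE:=\io\Big(\frac{u^2}2+c\theta\Big),
\]
and note that
\begin{equation}\label{dth}
c\,\frac d{dt}\io\theta=-\cD-\io\theta w .
\end{equation}
The total energy needed to realize a motion by oscillations is
\begin{equation}\label{B}
\cB:=\cE+\frac12\io(Pv-\theta)+\frac12\max_\T\Big(\frac\theta v-P\Big)\ \ge\ \cE .
\end{equation}
This quantity is convex in $P$ and does not change when a constant is added to $P$. Our aim is to
reach $v\equiv1$ while keeping $\cB<E_0$.

We first treat a frozen temperature, and apply a small excess pressure at the points of fastest
compression.

\begin{lem}\label{frozen}
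Let $v^0>0$, $u^0$ and $\hth>0$ belong to $C^\infty(\T)$, with $\io v^0=1$ and $\io u^0=0$, and let
$\eps>0$ and $\delta>0$. Then there is a smooth motion on $[0,1]$, starting from $(v^0,u^0)$, such that
for a suitable choice of $P$ and all $t\in[0,1]$,
\[
P\ge\frac\hth v-\eps,\qquad \io(Pv-\hth)\le2\eps\qquad\mbox{and}\qquad
\cF(t)+\frac\eps2\int_0^tM\le\cF(0)+\delta,
\]
where $\cF:=\io(\frac12u^2-\hth\ln v)$.
\end{lem}
\begin{proof}
Let $h$ be the reciprocal of a large integer, and write $\Delta z_i:=z_{i+1}-z_i$. Consider the periodic
system of ordinary differential equations
\[
h\dot v_i=\Delta u_i,\qquad h\dot u_i=-\Delta P_{i-1},\qquad P_i=p_i+r_i,\qquad p_i=\frac{\hth(ih)}{v_i},
\]
with $u_i(0)=u^0(ih)$, and with $v_i(0)$ the mean of $v^0$ over $[ih,(i+1)h]$. To define $r_i$, fix a
smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$, and let
\[
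w_i:=\frac{\Delta u_i}{hv_i},\qquad M_h:=\max_i(-w_i),\qquad
\lambda_i:=\prod_j\chi\Big(\frac{w_i-w_j}h\Big),\qquad r_i:=\frac{\eps\lambda_i}{h\sum_jv_j\lambda_j}.
\]
Here $\lambda_i=1$ if $w_i=-M_h$, so the system is smooth as long as all $v_i$ are positive. We have
$r_i\ge0$, $h\sum v_ir_i=\eps$ and $\Delta w_i\,\Delta r_i\le0$, and $r_i=0$ unless $w_i\le h-M_h$.
Moreover $h\sum v_i=1$, and summation by parts gives
\begin{equation}\label{den}
\frac d{dt}\,h\sum_i\Big(\frac{u_i^2}2-\hth(ih)\ln v_i\Big)=h\sum_iv_ir_iw_i\le-\eps(M_h-h).
\end{equation}
The sum on the left is bounded below because $\ln v_i\le v_i$. Hence $\int_0^tM_h\le C$ and
$v_i\ge\frac1C$, and the solution exists on $[0,1]$. Here and below, $C$ is independent of $h$.

Next let $g_i:=\sqrt{p_i}$, so that $\dot g_i=-\frac12g_iw_i$, and let
$Y:=\frac h2\sum v_iw_i^2+\frac2h\sum(\Delta g_i)^2$. The derivatives of the two sums in $Y$ are
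\[
\frac1h\sum\Delta w_i\Delta P_i-\frac h2\sum v_iw_i^3
\qquad\mbox{and}\qquad
-\frac1h\sum\Delta w_i\Delta p_i-\frac1h\sum(w_i+w_{i+1})(\Delta g_i)^2 .
\]
Thus $Y'\le M_hY$, and so $Y\le C$. Since $h\sum g_i^{-2}\le C$, the Cauchy--Schwarz inequality gives
$\sum|\Delta\ln g_i|\le C$. As $\min_iv_i\le1$, it follows that
\begin{equation}\label{dreg}
\frac1C\le v_i\le C,\qquad |u_i|\le C,\qquad |\Delta v_i|+|\Delta u_i|+|\Delta p_i|\le C\sqrt h .
\end{equation}

To interpolate, choose $0\le\phi_0\in C_0^\infty(\R)$ with $\sum_i\phi_0(\cdot-i)=1$, and let
$\phi_1(s):=\int_s^{s+1}\phi_0$ and $\phi_2(s):=\int_{s-1}^s\phi_1$. These functions have the same
properties as $\phi_0$. Then
\[
v:=\sum_{i\in\Z} v_i\phi_0\Big(\frac yh-i\Big),\qquad u:=\sum_{i\in\Z} u_i\phi_1\Big(\frac yh-i\Big),\qquad
P:=\sum_{i\in\Z} P_i\phi_2\Big(\frac yh-i\Big)
\]
satisfy $v_t=u_y\ge-M_hv$ and $u_t+P_y=0$ exactly. We restore the initial values by adding
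$\widetilde u:=u^0-u(\cdot,0)$ to $u$, and $v^0-v(\cdot,0)+t\widetilde u_y$ to $v$. These corrections, as
well as $\widetilde u_y$, tend to zero uniformly as $h\to0$. Hence $M\le(1+o(1))M_h+o(1)$.

By (\ref{dreg}), at distance $O(h)$ from $ih$ the functions $v$, $u$ and $\hth/v$ differ from $v_i$, $u_i$
and $p_i$ by $o(1)$, uniformly in $i$ and $t$. Therefore $P\ge\hth/v-o(1)$ and
$\io(Pv-\hth)=\eps+o(1)$, and $\cF$ differs from the sum in (\ref{den}) by $o(1)$. It remains to take
$h$ small.
\end{proof}

Integrability of $M$ has some immediate consequences.

\begin{lem}\label{cons}
Let a motion on $[t_1,T_\star)$, $T_\star\le\infty$, satisfy $\int_{t_1}^{T_\star}(M+\cD)<\infty$. Then
there is $\Lambda>0$ such that
\[
\frac1v\le\Lambda,\qquad\theta\le\Lambda,\qquad |u|\le M\qquad\mbox{and}\qquad\io|w|\le2\Lambda M .
\]
As $t\nearrow T_\star$, $v(\cdot,t)$ converges in $L^1(\T)$, and $\io\theta$ has a positive limit.
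\end{lem}
\begin{proof}
The first two bounds follow from $w\ge-M$ and the maximum principle for (\ref{heat}). Since
$\io(v_t)_+=\io(v_t)_-\le M$, we obtain the other two bounds and the convergence of $v$. By
(\ref{dth}), $\io\theta$ converges. The limit is positive by Jensen's inequality, because
$\io(c\ln\theta+\ln v)$ is constant and $\io\ln v\le0$.
\end{proof}

Given $\eps>0$, we call $\hth\in C^0(\T)$ {\em acceptable} at time $t$ if
\begin{equation}\label{acc}
\hth>\theta,\qquad \io(\hth-\theta)<\eps\qquad\mbox{and}\qquad
\io(\hth-\theta)w<\frac\eps4M+\frac12\cD+\eps e^{-t}.
\end{equation}
This is an open condition in $(\hth,t)$. At a given time it holds for all $\hth>\theta$ which are
uniformly close enough to $\theta$. The next lemma is the main step of this section. It needs
neither an upper bound for $v$ nor uniform convergence of $\theta$.

\begin{lem}\label{zeno}
In the situation of Lemma \ref{cons}, suppose that $T_\star<\infty$ and that $\io u^2$ is bounded. Then
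there are $t'<T_\star$ and a nonempty open subset of $C^0(\T)$ whose elements are acceptable at all
times in $[t',T_\star)$.
\end{lem}
\begin{proof}
The functions $v(\cdot,t)$ form a relatively compact subset of $L^1(\T)$. So there is a nondecreasing
$\mu$ with $\mu(0+)=0$ such that $\int_Av\le\mu(|A|)$ for all $t$ and all measurable $A$. In particular,
\begin{equation}\label{equi}
|k(y)-k(y')|^2\le\mu(|y-y'|)\io\frac{k_y^2}v\qquad\mbox{for all }k\in C^1(\T).
\end{equation}
Let $\cG:=\io\theta_y^2/v\le\Lambda\cD/\kappa$. There are times $t_\star$ arbitrarily close to $T_\star$
such that $\cG(t_\star)\le1+\cG(t)$ for all $t\in[t_\star,T_\star)$. For such a time let
$\lambda:=\exp(\frac1c\int_{t_\star}^{T_\star}M)$, where we may assume that $\lambda\le2$ and
$\lambda^c\le2$. Let $\vartheta$ solve
\[
c\vartheta_t=\kappa\Big(\frac{\vartheta_y}v\Big)_y,\qquad\vartheta(\cdot,t_\star)=\theta(\cdot,t_\star).
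\]
From
\[
\frac d{dt}\io\frac{\vartheta_y^2}v+\frac{2c}\kappa\io\vartheta_t^2=-\io w\frac{\vartheta_y^2}v
\le M\io\frac{\vartheta_y^2}v
\]
we get $\io\vartheta_y^2/v\le2\cG(t_\star)$ and $\vartheta_t\in L^2(\T\times(t_\star,T_\star))$. By
(\ref{equi}), $\vartheta(\cdot,t)$ therefore converges uniformly to some $\vartheta_\star$ as
$t\nearrow T_\star$.

Equation (\ref{heat}) implies $c\theta_t\le\kappa(\theta_y/v)_y+M\theta$. By comparison, the function
$k:=\lambda\vartheta-\theta$ thus satisfies
\begin{equation}\label{k}
0\le k\le2\Lambda,\qquad \io\frac{k_y^2}v\le18(1+\cG),\qquad
\io k=\lambda\io\theta(\cdot,t_\star)-\io\theta .
\end{equation}
As $t_\star\nearrow T_\star$, the last expression tends to zero uniformly in $t\in[t_\star,T_\star)$. By
equi-integrability, so does $\io kv$. We claim that if $t_\star$ is close enough to $T_\star$, then
\begin{equation}\label{kw}
\io kw\le\frac\eps8M+\frac12\cD\qquad\mbox{on }[t_\star,T_\star).
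\end{equation}

Since $w+M\ge0$ and $\Lambda v\ge1$, we have $w\le\Lambda(u_y+Mv)$. Let $u^L$ be the truncation of $u$ at
the levels $\pm L$. The positive and negative parts of $(u-u^L)_y$ have the same integral, which is at
most $M\int_{\{|u|>L\}}v\le M\mu(CL^{-2})$, where $C$ is a bound for $\io u^2$. Integrating
$\io k\,u^L_y$ by parts and using (\ref{k}), we obtain
\[
\io kw\le\Lambda M\io kv+2\Lambda^2\mu(CL^{-2})M+\Lambda L\sqrt{18(1+\cG)} .
\]
Fix $L$ so that the second term is at most $\frac\eps{16}M$. Then fix $G_1$ so that the third term is
at most $\frac\kappa{2\Lambda}\cG\le\frac12\cD$ whenever $\cG\ge G_1$. Neither choice depends on
$t_\star$, and so (\ref{kw}) follows at all times with $\cG\ge G_1$. At times with $\cG<G_1$,
(\ref{equi}) and (\ref{k}) give $k$ a modulus of continuity independent of $t$ and $t_\star$. Smallness
of $\io k$ then implies smallness of $\max k$, and (\ref{kw}) follows from $\io|w|\le2\Lambda M$.

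Finally, fix $t_\star$ such that (\ref{kw}) holds and $\io k<\frac\eps2$, and fix $\delta>0$ with
$3\delta\le\frac\eps2$ and $6\Lambda\delta\le\frac\eps8$. Choose $t'\ge t_\star$ such that
$\lambda|\vartheta-\vartheta_\star|<\delta$ for $t\ge t'$. If
$\delta<\hth-\lambda\vartheta_\star<2\delta$, then $0<\hth-\theta-k<3\delta$ for $t\in[t',T_\star)$, and
(\ref{acc}) follows.
\end{proof}

We can now join frozen steps to a global motion. From here on, $t_1>0$ is fixed, and smooth values of
$v>0$, $u$ and $\theta>0$ with $\io v=1$ and $\io u=0$ are prescribed at time $t_1$.

\begin{lem}\label{glob}
Suppose that $\eps:=\frac15(E_0-\cE(t_1))>0$. Then there is a motion on $[t_1,\infty)$ such that
$\int_{t_1}^\infty(M+\cD)<\infty$ and, for a suitable choice of $P$,
\begin{equation}\label{gl}
\cE\le E_0-3\eps,\qquad P\ge\frac\theta v-\eps\qquad\mbox{and}\qquad\io(Pv-\theta)\le3\eps .
\end{equation}
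In particular, $\cB\le E_0-\eps$.
\end{lem}
\begin{proof}
Fix a sequence $(\hth_j)_{j\ge1}$ of smooth positive functions which is dense in the set of positive
functions in $C^0(\T)$. Every nonempty open subset of this set contains infinitely many of its terms.

Let $T_1:=t_1$ and $j_0:=0$. Once the motion is defined up to $T_n$, let $j_n$ be the smallest index
larger than $j_{n-1}$ such that $\hth_{j_n}$ is acceptable at time $T_n$. Continue the motion by Lemma
\ref{frozen}, with $\hth=\hth_{j_n}$ and $\delta=2^{-n}\eps$. Let $T_{n+1}$ be the first time in
$(T_n,T_n+1]$ at which $\hth_{j_n}$ is not acceptable, and let $T_{n+1}:=T_n+1$ if there is none.

On $[T_n,T_{n+1}]$, (\ref{dth}) gives $(\cE-\cF)'=\io(\hth-\theta)w-\cD$. Combining this with
(\ref{acc}) and Lemma \ref{frozen}, and summing over the steps, we obtain
\[
\cE(t)+\int_{t_1}^t\Big(\frac\eps4M+\frac12\cD\Big)\le\cE(t_1)+2\eps=E_0-3\eps .
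\]
The other two inequalities in (\ref{gl}) follow directly from (\ref{acc}) and Lemma \ref{frozen}.

Suppose that $T_n\nearrow T_\star<\infty$. Take $t'$ and the open set from Lemma \ref{zeno}. Choose $n$
with $T_n>\max\{t',T_\star-1\}$, and $j>j_n$ such that $\hth_j$ lies in this open set. The indices
increase strictly, and after step $n$ our rule cannot skip $j$. Thus $j_m=j$ for some $m>n$. But then
$\hth_{j_m}$ is still acceptable at time $T_{m+1}<T_m+1$, which is a contradiction.
\end{proof}

At suitable late times this motion is almost static, and the gas can be moved slowly to uniform
density.

\begin{lem}\label{rest}
If $\cE(t_1)<E_0$, then there is a motion on $[t_1,\infty)$ such that $\sup\cB<E_0$ and $v\equiv1$ for
all large $t$.
\end{lem}
\begin{proof}
Start with the motion from Lemma \ref{glob}, and let $\theta_\star>0$ be the limit of $\io\theta$. Choose
$s_n\in[2n,2n+1]$ with $(M+\cD)(s_n)\to0$. Let $\overline P_n(y)$ be the mean of $P+\eps$ over
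$I_n:=[s_{n-1},s_n]$. By (\ref{mot}) and $|u|\le M$, the oscillation of $\overline P_n$ tends to zero. The
oscillation of $\theta(\cdot,t)$ is at most $(\Lambda\cD/\kappa)^{1/2}$, so that
$\int_{I_n}\|\theta-\theta_\star\|_{L^\infty}\to0$. Moreover, $v(\cdot,t)\le(1+o(1))\,v(\cdot,t')$ for
$t\le t'$ in $I_n$. With (\ref{gl}), these facts give
\[
\max_\T\frac{\theta_\star}{v(\cdot,s_n)}\le\max_\T\overline P_n+o(1)
\le\io\overline P_n\,v(\cdot,s_{n-1})+o(1)\le\theta_\star+4\eps+o(1).
\]
Write $H(v):=c-\frac12+\frac12\max\frac1v\ge c$. Since $c\theta_\star\le E_0-3\eps$, we conclude that
\begin{equation}\label{H}
\theta_\star H(v(\cdot,s_n))\le E_0-\eps+o(1).
\end{equation}

We now redefine the motion after $s_n$ by
\[
v(\cdot,s_n+s):=v(\cdot,s_n)+\Big(s-\frac{s^2}2\Big)v_t(\cdot,s_n),\qquad0\le s\le1,
\]
and by $v:=v_1:=v(\cdot,s_n+1)$ afterwards. Uniformly for $t\ge s_n$, the velocity and the oscillation of
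$P$ are $o(1)$, and so are $\int_{s_n}^tM$ and $\int_{s_n}^t\io|w|$. Hence $\theta\le\theta_\star+o(1)$ and
$\io\ln\theta=\ln\theta_\star+o(1)$, so that $\io\theta=\theta_\star+o(1)$. By (\ref{H}) we can fix $n$ such
that $\cB\le E_0-\frac\eps2$ for all $t$.

For any motion, let $z:=\ln\theta$ and $I:=\io z_y^2/v$. Since $z_y/v$ has a zero, we have
$I\le\io((z_y/v)_y)^2$, and (\ref{heat}) with Young's inequality gives
\begin{equation}\label{I}
I'\le-\frac\kappa cI+MI+\frac1{c\kappa}\io w^2 .
\end{equation}
The oscillation of $z$ is at most $\sqrt I$. So while $v=v_1$, the temperature tends uniformly to a
constant $\theta_1$, and $\theta_1H(v_1)\le E_0-\frac\eps2$.

Finally, let $\chi$ be smooth and nondecreasing with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on
$[2,\infty)$. For large $L$, put $v:=v_1+\chi(t/L)(1-v_1)$ for $t\ge L$. As $L\to\infty$, the functions
$u$ and $w$, the oscillation of $P$ and, by (\ref{I}), that of $z$ tend to zero uniformly for $t\ge L$.
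By concavity $\io\ln v\ge\io\ln v_1$, and hence $\io z\le\ln\theta_1$. Also $H(v)\le H(v_1)$. Therefore
$\cB\le\theta_1H(v_1)+o(1)$ for $t\ge L$, and it suffices to take $L$ large.
\end{proof}

The jumps of $P$ in time can be removed by mollification.

\begin{lem}\label{smooth}
Suppose that in addition a smooth $P$ is prescribed at time $t_1$, and that $\cB(t_1)<E_0$. Then there
is a smooth motion on $[t_1,\infty)$ with these initial values of $v,u,\theta$ and $P$, such that
$\sup\cB<E_0$ and $v\equiv1$ for all large $t$.
\end{lem}
\begin{proof}
Keep $P$ independent of time on a short interval $[t_1,t_1']$, on which $\cB<E_0$ persists. Since
$\cE\le\cB$, we can continue from $t_1'$ by Lemma \ref{rest}. Normalize $P$ by $\io P=0$. Let
$\widetilde v^\delta$ be a mollification of $v$ in time with a nonnegative kernel, and let
$v^\delta:=v+\chi(t)(\widetilde v^\delta-v)$, where the smooth function $\chi$ passes from $0$ to $1$
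within a compact subset of $(t_1,t_1')$.

This is a smooth motion, and $v^\delta$, $v^\delta_y$ and $v^\delta_t$ converge uniformly as
$\delta\to0$. The difference $d:=\ln\theta^\delta-\ln\theta$ solves
\[
cd_t-\kappa\Big(\frac{d_y}{v^\delta}\Big)_y
=w-w^\delta+\kappa\Big(\Big(\frac1{v^\delta}-\frac1v\Big)(\ln\theta)_y\Big)_y .
\]
The right side tends to zero uniformly and vanishes after a fixed time, so $d\to0$ uniformly. The
stress $P^\delta$ differs from the mollification of $P$ by $o(1)$. Since $\cB$ is convex in $P$, and
$v,u,\theta$ are uniformly continuous, we get $\sup\cB^\delta\le\sup\cB+o(1)$.
\end{proof}

\section{A global relaxed solution. Proof of Theorem \ref{main}}\label{end}
We look for functions $v,u,\theta,P$ and $\varphi$ of $(y,t)$ such that
\begin{equation}\label{lag}
v_t=u_y,\qquad u_t+P_y=0,\qquad e_t+\Big(Pu-\frac{\kappa\theta_y}v+\varphi\Big)_y=0,\qquad
e:=\frac{u^2}2+c\theta+\frac{Pv-\theta}2,
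\end{equation}
and we write
\[
\Sigma:=(c\ln\theta+\ln v)_t-\kappa\Big(\frac{\theta_y}{v\theta}\Big)_y .
\]
With $P=\frac\theta v+r$, (\ref{lag}) is the same as (\ref{forced}), and
\begin{equation}\label{Sig}
\theta\Sigma=\frac{\kappa\theta_y^2}{v\theta}-\frac32ru_y-\frac12r_tv-\varphi_y .
\end{equation}
Where $\theta_y\ne0$, the first term leaves room to create an excess pressure. A fast front can then
carry it around the torus.

\begin{lem}\label{start}
Suppose that the smooth solution is not constant at time $T$. Then there are $t_1>t_0>T$ and a smooth
solution of (\ref{forced}) on $[t_0,t_1]$, starting from the smooth solution at time $t_0$, such that
$\varphi$ is a constant multiple of $r$ and
\[
r(\cdot,t_0)=0,\qquad r(\cdot,t_1)>0\qquad\mbox{and}\qquad\Sigma\ge r_t\ge0 .
\]
\end{lem}
\begin{proof}
Suppose that $\theta_y\equiv0$ for $t\in(T,\Tm)$. Then $u_y/v=-c\theta_t/\theta$ depends on $t$ only, and
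so it vanishes, because $\io u_y=0$. Hence $u=0$ and $(\theta/v)_y=0$, and the solution is constant,
contrary to our assumption. Thus $\theta_y(\cdot,t_0)\not\equiv0$ for some $t_0\in(T,\Tm)$, and after a
shift $\theta_y(0,t_0)\ne0$.

Take $\tau$ and $C$ from Lemma \ref{local}. There are $\ell\in(0,1)$, $\delta\in(0,\frac\tau3)$ and
$c_1>0$ such that, with $t_1:=t_0+3\delta$, all solutions in that lemma satisfy $|\theta_y|\ge c_1$ on
$[0,\ell]\times[t_0,t_1]$. Let $\chi\ge0$ be smooth with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on
$[\ell,\infty)$. Let $\phi(s):=e^{-1/s}$ for $s>0$ and $\phi(s):=0$ otherwise, and put
\[
Y(y,t):=\sum_{n\in\Z}\chi(y+n)\,\phi\big(t-t_0-\delta(y+n)\big).
\]
Then $Y(\cdot,t_0)=0$, $Y(\cdot,t_1)>0$ and $0\le Y\le Y_t$ for $t\le t_1$. Outside $[0,\ell]$ we have
$Y_y=-\delta Y_t$. Choose $r:=\eps Y$ and $\varphi:=\frac{3C}\delta r$, with $\eps>0$ so small that Lemma
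\ref{local} applies. Outside $[0,\ell]$, (\ref{Sig}) gives $\theta\Sigma\ge(3C-2C)r_t\ge\theta r_t$. On
$[0,\ell]$ the same inequality holds for small $\eps$, since $|\theta_y|\ge c_1$ there.
\end{proof}

We follow this initial phase by the motion from Lemma \ref{smooth}, and at the end convert the reserve
into heat.

\begin{lem}\label{assemble}
Suppose that the smooth solution is not constant at time $T$. Then there is a relaxed solution which
agrees with the smooth solution for $t\le T$ and with $(\rho,u,\theta)=(1,0,\theta_\infty)$ for large $t$,
whose density is bounded away from zero, and which satisfies (\ref{sub}) for some $R>0$ and some
nonempty bounded open set $\cO\subset\T\times(T,\infty)$.
\end{lem}
\begin{proof}
On $[0,t_0]$ we use the smooth solution, with $P=\frac\theta v$ and $\varphi=0$. On $[t_0,t_1]$ we use
Lemma \ref{start}. Since $\io e=E_0$, we have $\cB(t_1)=E_0-\frac12\min r(\cdot,t_1)<E_0$.

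On $[t_1,t_2]$, with $t_2$ to be chosen, we use Lemma \ref{smooth}, so that $\Sigma=0$. We fix the free
constant in $P$ by $\io e=E_0$, which makes $P$ continuous at $t_1$, and we put
\begin{equation}\label{phi}
\varphi:=\frac{\kappa\theta_y}v-Pu-\int_0^ye_t .
\end{equation}
This function is periodic, and (\ref{lag}) holds. As $\cB=E_0+\frac12\max(\frac\theta v-P)<E_0$, we have
$P>\frac\theta v$.

For large $t$ this motion has $v\equiv1$. Hence $\ln\theta$ converges in $C^2(\T)$ to a constant
$\ln\theta_\infty-\lambda$, where $\lambda>0$ because $\sup\cE<E_0$. For large $t_2$, the function
$\widetilde z:=\ln\theta(\cdot,t_2)-\ln\theta_\infty+\lambda$ is therefore as small in $C^2(\T)$ as we wish.
On $[t_2,t_2+1]$ we write $s:=t_2+1-t$ and set
\[
v:=1,\qquad u:=0,\qquad\ln\theta:=\ln\theta_\infty-\lambda s+s^2\widetilde z,\qquad
P:=2E_0-(2c-1)\io\theta,
\]
with $\varphi$ given by (\ref{phi}). Then $\io e=E_0$ and (\ref{lag}) hold. For small $\widetilde z$ we have
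$\Sigma=c\lambda-2cs\widetilde z-\kappa s^2\widetilde z_{yy}>0$, and
\[
P-\theta=2c\Big(\theta_\infty-\io\theta\Big)+\io\theta-\theta
\]
lies between two positive multiples of $s$. Since $\theta_y$ and $\theta_{yt}$ are $O(s)$, so is
$\varphi$. For $t\ge t_2+1$ we use the constant state.

Next, for $\beta\in(0,1]$ we define
\[
b:=\beta r\ \mbox{ on }[t_0,t_1],\qquad b:=\beta r(\cdot,t_1)\ \mbox{ on }[t_1,t_2],\qquad
b:=\beta s\,r(\cdot,t_1)\ \mbox{ on }[t_2,t_2+1],
\]
and $b:=0$ at all other times. Then $b_t\le\Sigma$. Let $\overline W$ be the state with
\[
\rho=\frac1v,\qquad\xi=\frac u{\theta^{1/2}},\qquad q=\frac{\kappa\theta_y}{v\theta^{3/2}}
\qquad\mbox{and type}\qquad\Big(\frac{Pv}\theta-1,\ b,\ 0,\ \frac{2v\varphi}{\theta^{3/2}}\Big),
\]
and regard it and $\overline\theta:=\theta$ as functions of $(x,t)$. The fields in (\ref{fields}) are then
\begin{gather*}
J=\rho u,\qquad \Pi=\rho u^2+P,\qquad E=\rho e,\qquad F=\rho eu+Pu-\kappa\theta_x+\varphi,\\
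S=\rho(c\ln\theta+\ln v-b),\qquad G=Su-\frac{\kappa\theta_x}\theta,\qquad Q=\kappa\theta_x .
\end{gather*}
On each of the five time intervals, (\ref{relax}) is thus the Eulerian form of (\ref{lag}) and of
$b_t\le\Sigma$. Since $v,u,\theta,P$ and $b$ are continuous, (\ref{relax}) also holds across the
junctions.

Let $\cO$ be the set where $b>0$ and $t\notin\{t_1,t_2\}$. The type vanishes a.e.~outside $\cO$. In $\cO$
the ratio of $a$ to $b/\beta$ lies between two positive constants, and $|g|$ is bounded by a multiple of
$b/\beta$. Moreover $N(\overline W)$ is bounded. If we fix $\beta$ small and then $\Lambda$ large,
(\ref{conec}) holds in $\cO$, and Lemma \ref{cone} yields (\ref{sub}).
\end{proof}

The main result now follows.

\begin{proof}[Proof of Theorem \ref{main}]
If the smooth solution is constant at time $T$, then it remains so, and it has all the stated
properties. Otherwise we apply Lemma \ref{baire} to the relaxed solution from Lemma \ref{assemble}.
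This gives infinitely many relaxed solutions with $W\in K$ a.e., which agree with the smooth solution
for $t\le T$ and with the constant state for large $t$. For each of them,
$(\rho,u,\theta)$ with $u:=\theta^{1/2}m_1/\rho$ is a global entropy solution. It satisfies
(\ref{bounds}), because $W\in\overline{\cH^R}$ a.e.~in $\cO$ and
$\frac12\overline\theta\le\theta\le2\overline\theta$. These solutions are distinct, since
$(\rho,u,\theta)$ determines $W$.
\end{proof}

\end{document}
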